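\documentclass[reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\ZD}{Z^{\mathrm{D}}}
\newcommand{\ZN}{Z^{\mathrm{N}}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{Equivariant heat traces and isospectral convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that one cannot hear the shape of a convex polytope: for every $n\geq 4$ there are noncongruent convex polytopes in $\bbR^n$ with the same Dirichlet spectrum and the same Neumann spectrum. We also show that the Dirichlet spectrum of a Euclidean domain does not determine its Neumann spectrum, even if the domain is convex. These examples exist in every dimension $n\geq 16$. Both constructions are explicit and rest on the heat trace in the presence of an isometry. The second uses an exact formula for the trace of a half-turn of $\bbR^4$ in terms of two-dimensional spectra.
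\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A bounded domain $\Omega\subset\bbR^n$ with Lipschitz boundary has two classical spectra, namely the eigenvalues of the Laplacian $\Delta=-\sum\partial_i^2$ with Dirichlet and with Neumann boundary conditions. Mark Kac \cite{Kac} asked whether the first of these determines $\Omega$ up to congruence. Hajime Urakawa \cite{Ura} showed that it does not when $n\geq4$, and Carolyn Gordon, David Webb and Scott Wolpert \cite{GWW} later found isospectral polygons in the plane (see also \cite{BCDS}). These polygons are not convex. Gordon and Webb obtained convex examples in the hyperbolic plane \cite{GWhyp} and, by modifying Urakawa's domains, in $\bbR^n$ for $n\geq4$ \cite{GW}. The Euclidean examples are cones truncated by a round sphere, and the sphere is needed in order to separate variables. In the positive direction, the spectrum distinguishes triangles from one another \cite{Durso}, \cite{GM}. This leaves the following form of Kac's question.

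\begin{question}\label{q:polytope}
Is a convex polytope in $\bbR^n$ determined, among convex polytopes, by its Dirichlet spectrum or by its Neumann spectrum?
\end{question}

The planar case is a longstanding open problem (see, e.g., \cite{ellipse}), and we know of no earlier answer in any dimension $n\geq2$.

The Euclidean examples just mentioned, and all others known to us, are isospectral for both boundary conditions at once. For domains built by reflecting a tile there is a simple reason: multiplying by the orientation of the tiles turns a Dirichlet transplantation into a Neumann one. Pierre B\'erard and David Webb \cite{BW} separated the two spectra for flat surfaces with boundary by giving up orientability (see also \cite{Her}). This is not an option for a domain in $\bbR^n$, which suggests a second question.

\begin{question}\label{q:DN}
Does the Dirichlet spectrum of a bounded Lipschitz domain in $\bbR^n$ determine its Neumann spectrum?
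\end{question}

We show that the answer to both questions is no.

\begin{thm}\label{thm:polytope}
For every $n\geq4$ there are two noncongruent convex polytopes in $\bbR^n$ with the same Dirichlet spectrum and the same Neumann spectrum. For $n=4$ they can be chosen with $18$ facets.
\end{thm}

\begin{thm}\label{thm:DN}
For every $n\geq16$ there are two bounded convex domains in $\bbR^n$ with the same Dirichlet spectrum and different Neumann spectra.
\end{thm}

The domains in Theorem \ref{thm:DN} are easy to write down. Put $\bbR_+=(0,\infty)$ and
\begin{equation}\label{eqn:cones}
C_1=\bbR^4,\quad C_2=\bbR^3\times\bbR_+,\quad C_3=\bbR^2\times\bbR_+^2,\quad C_4=\bbR\times\bbR_+,\quad C_5=\bbR_+^2 .
\end{equation}
For $n=16$ the two domains are $\Omega_\epsilon$ and $\Omega_{-\epsilon}$, where $\epsilon>0$ is small and
\begin{equation}\label{eqn:Omega}
\Omega_\epsilon=\Big\{y=(y_1,\dots,y_5)\in C_1\times\dots\times C_5:\ |y|^{20}+\epsilon\prod_{i<j}\big(|y_j|^2-|y_i|^2\big)<1\Big\}.
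\end{equation}

Twisted heat traces also appear in the work of Emily Dryden, Victor Guillemin and Rosa Sena-Dias \cite{DGS} on toric orbifolds. Extending a theorem of Harold Donnelly \cite{Don}, they use the fact that the heat trace twisted by an isometry behaves asymptotically like the heat trace of the fixed point set. From these twisted traces they read off facet data of a generic moment polytope, which they then recover by Minkowski's theorem. We use twisted traces in the opposite direction. If a symmetric convex body is cut along mirrors, the heat trace of a piece is an average of twisted traces of the body, and we arrange for different pieces to give the same average.

For Theorem \ref{thm:polytope} the two averages agree term by term. This is an instance of the method of Toshikazu Sunada \cite{Sun}, in the form for groups with fixed points due to B\'erard \cite{Ber}; what is new is a group for which both pieces are convex. For Theorem \ref{thm:DN} such an argument cannot work, since it would apply to both boundary conditions. We use instead an exact identity that resembles the localization in \cite{DGS}. On any radially symmetric domain, the Dirichlet trace of a half-turn of $\bbR^4$ is \emph{equal} to a difference of two planar heat traces. This gives a linear relation among the five cones \eqref{eqn:cones}, even though their dimensions differ, and leads to the following identity.

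\begin{thm}\label{thm:alternating}
For a bounded open set $Q\subset\bbR_+^5$, let
\[
\Omega(Q)=\{y\in C_1\times\dots\times C_5:\ (|y_1|,\dots,|y_5|)\in Q\},
\]
and let $\ZD_{\Omega(Q)}$ be its Dirichlet heat trace. If $S_5$ acts on $\bbR_+^5$ by permuting coordinates, then
\[
\sum_{\sigma\in S_5}\sgn(\sigma)\,\ZD_{\Omega(\sigma Q)}(t)=0\qquad\text{for all } t>0 .
\]
\end{thm}

\noindent The idea of turning a linear relation into an equality between two objects, by means of a determinant and the alternating group, is due to Michael Larsen and Richard Pink \cite{LP}, who used it for dimension data of Lie groups. The use of generating functions to compare the spectra of cones goes back to \cite{BB} and \cite{Ura}.

Our results leave Question \ref{q:polytope} open for $n=2,3$ and Question \ref{q:DN} open for $2\le n\le15$. All of our domains have edges, so they do not bear on Kac's question for smooth boundaries.

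The paper is arranged as follows. In \S\ref{sec:back} we recall how the spectrum of a piece of a symmetric convex body is expressed by twisted traces. In \S\ref{sec:cones} we compute the trace of a half-turn and deduce Theorem \ref{thm:alternating}. Theorem \ref{thm:polytope} is proved in \S\ref{sec:polytopes}, which depends only on \S\ref{sec:back}, and Theorem \ref{thm:DN} is proved in \S\ref{sec:neumann}.

\section{Background on convex bodies and their chambers}\label{sec:back}

Let $\Omega\subset\bbR^n$ be open and bounded. The Dirichlet and Neumann Laplacians are the operators associated to the form $\int_\Omega|\nabla u|^2$ on $H^1_0(\Omega)$ and $H^1(\Omega)$, respectively. We use the Neumann Laplacian only for convex $\Omega$, in which case the boundary is Lipschitz. Both spectra are then discrete, and the \emph{heat traces} $\ZD_\Omega(t)$ and $\ZN_\Omega(t)$, defined as $\Tr e^{-t\Delta}$, are finite for $t>0$. Two spectra agree, with multiplicities, exactly when the heat traces agree. For either boundary condition, the heat trace of a product is the product of the heat traces.

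By a \emph{convex body} we mean a nonempty bounded open convex set, and we take polytopes to be open as well.

\begin{defn}
Let $K$ be a convex body and let $g\in O(n)$ preserve $K$. The \emph{equivariant heat traces} $\ZD_K(g,t)$ and $\ZN_K(g,t)$ are the traces of $g\,e^{-t\Delta}$ on $L^2(K)$ for the two boundary conditions.
\end{defn}

Symmetries of $K$ commute with $e^{-t\Delta}$. Hence these traces depend only on the conjugacy class of $g$ in the symmetry group of $K$.

Let $e_1,\dots,e_k\in\bbR^n$ be orthonormal. The reflections in the hyperplanes $e_i^\perp$ generate a group $H$ of order $2^k$. We call
\[
C=\{x\in\bbR^n: x\cdot e_i>0,\ i=1,\dots,k\}
\]
a \emph{chamber} of $H$, and we call the hyperplanes its \emph{walls}. The next lemma is the classical reflection principle.

\begin{lemma}\label{lem:reflection}
Let $K$ be an $H$-invariant convex body. The Neumann spectrum of $K\cap C$ is the spectrum of the Neumann Laplacian of $K$ on $H$-invariant functions. The Dirichlet spectrum of $K\cap C$ is the spectrum of the Dirichlet Laplacian of $K$ on functions that are odd across every wall. Consequently
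\[
\ZN_{K\cap C}(t)=\frac1{|H|}\sum_{h\in H}\ZN_K(h,t),\qquad
\ZD_{K\cap C}(t)=\frac1{|H|}\sum_{h\in H}\det(h)\,\ZD_K(h,t).
\]
\end{lemma}

\begin{proof}
Even reflection maps $H^1(K\cap C)$ bijectively onto the invariant functions in $H^1(K)$. Odd reflection maps $H_0^1(K\cap C)$ bijectively onto the odd functions in $H^1_0(K)$, because an odd function has zero trace on the walls. Both maps multiply $\int|u|^2$ and $\int|\nabla u|^2$ by $|H|$, so they identify the corresponding operators. The orthogonal projections onto the two subspaces of $L^2(K)$ are $|H|^{-1}\sum h$ and $|H|^{-1}\sum\det(h)h$, which gives the formulas.
\end{proof}

\begin{exa}\label{exa:ball}
Let $B^d$ be the unit ball of $\bbR^d$, and let $B^d_k$ be the part of it where the last $k$ coordinates are positive. Let $\theta=\operatorname{diag}(1,1,-1,-1)$ be a half-turn of $\bbR^4$. All reflections are conjugate in $O(4)$, so Lemma \ref{lem:reflection} gives
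\[
\ZD_{B^4}(\theta,t)=\ZD_{B^4}(t)-4\ZD_{B^4_1}(t)+4\ZD_{B^4_2}(t).
\]
The fixed point set of $\theta$ is a disk of area $\pi$, and $I-\theta$ has determinant $4$ on its normal space. The fixed point formula of \cite{Don}, \cite{DGS} therefore suggests that, to leading order, this trace should be that of a planar region of area $\pi/4$.
\end{exa}

\noindent We will see in \S\ref{sec:cones} that it is exactly the trace of a half disk minus that of a quarter disk.

\section{Equivariant heat traces for cones}\label{sec:cones}

Write the cones \eqref{eqn:cones} as $C_j=\bbR^{d_j-k_j}\times\bbR_+^{k_j}$, so that the pairs $(d_j,k_j)$ are
\[
(4,0),\quad(4,1),\quad(4,2),\quad(2,1),\quad(2,2).
\]
Let $\Sigma_j=C_j\cap S^{d_j-1}$ and $\delta_j=d_j/2-1$. By odd reflection, the Dirichlet eigenfunctions of $\Sigma_j$ are the spherical harmonics that are odd in each of the last $k_j$ coordinates. A harmonic of degree $l$ has eigenvalue
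\[
l(l+d_j-2)=\nu^2-\delta_j^2,\qquad\text{where }\nu=l+\delta_j .
\]
We call $\nu$ its \emph{order}. In all five cases the orders are positive integers. Let $m_j(\nu)$ be the dimension of the space of Dirichlet eigenfunctions of $\Sigma_j$ of order $\nu$.

\begin{lemma}\label{lem:relation}
For every $\nu\geq1$ we have
\[
m_1(\nu)-4m_2(\nu)+4m_3(\nu)=m_4(\nu)-m_5(\nu).
\]
\end{lemma}

\begin{proof}
A homogeneous polynomial is uniquely a harmonic polynomial plus $|x|^2$ times a polynomial, and this decomposition respects parity in each variable. Therefore
\[
f_j(z):=\sum_\nu m_j(\nu)z^\nu
=\frac{z^{\delta_j}(1-z^2)}{(1-z)^{d_j-k_j}}\Big(\frac{z}{1-z^2}\Big)^{k_j}
=\frac{z^{\delta_j}(1-z^2)}{(1-z)^{d_j}}\Big(\frac{z}{1+z}\Big)^{k_j}.
\]
It follows that
\[
f_1-4f_2+4f_3=\frac{z(1-z^2)}{(1-z)^4}\Big(\frac{1-z}{1+z}\Big)^2=\frac{z}{1-z^2},
\]
while
\[
f_4-f_5=\frac{z}{1-z}-\frac{z^2}{1-z^2}=\frac{z}{1-z^2}. \qedhere
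\]
\end{proof}

The left side of the relation is the trace of $\theta$ on the harmonics of order $\nu$. To make use of the relation we need the radial problem to depend only on the order, and not on the dimension. This is where the Dirichlet condition enters.

Let $Q\subset\bbR_+^5$ be open and bounded, and let $\nu=(\nu_1,\dots,\nu_5)$ be a vector of positive integers. Let $A(Q,\nu)$ be the operator on $L^2(Q,r_1\cdots r_5\,dr)$ associated to the closure of the form
\begin{equation}\label{eqn:form}
\int_Q\sum_{j=1}^5\Big(|\partial_jv|^2+\frac{\nu_j^2}{r_j^2}|v|^2\Big)\,r_1\cdots r_5\,dr,\qquad v\in C_c^\infty(Q).
\end{equation}

\begin{lemma}\label{lem:separation}
The Dirichlet Laplacian of $\Omega(Q)$ is unitarily equivalent to the direct sum, over all $\nu$, of $m_1(\nu_1)\cdots m_5(\nu_5)$ copies of $A(Q,\nu)$.
\end{lemma}

\begin{proof}
Polar coordinates in each factor identify $\Omega(Q)$ with $Q\times\Sigma_1\times\dots\times\Sigma_5$. Fix an orthonormal basis of Dirichlet eigenfunctions on each $\Sigma_j$. For basis elements $Y_j$ of order $\nu_j$ and for $v\in C_c^\infty(Q)$, set
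\begin{equation}\label{eqn:ansatz}
u=v(r)\prod_{j=1}^5r_j^{-\delta_j}Y_j .
\end{equation}
Such functions lie in $H^1_0(\Omega(Q))$, and their span is dense there. Indeed, the coefficients of a test function in the basis $Y_1\cdots Y_5$ are smooth and supported in a fixed compact subset of $Q$, and the expansion converges in $H^1$. Functions \eqref{eqn:ansatz} coming from different choices of $(Y_1,\dots,Y_5)$ are orthogonal both in $L^2$ and for the energy form.

The radial measure in the $j$th factor is $r_j^{2\delta_j+1}dr_j$. So the $L^2$ norm of $u$ is the norm of $v$ in $L^2(Q,r_1\cdots r_5\,dr)$. For real $v$, the contribution of the $j$th factor to the energy is the integral, over the other variables, of
\begin{multline}\label{eqn:parts}
\int\Big[\Big(\partial_jv-\frac{\delta_jv}{r_j}\Big)^2+\frac{\nu_j^2-\delta_j^2}{r_j^2}v^2\Big]r_j\,dr_j\\
=\int\Big[(\partial_jv)^2+\frac{\nu_j^2}{r_j^2}v^2\Big]r_j\,dr_j-\delta_j\int\partial_j(v^2)\,dr_j .
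\end{multline}
The last integral vanishes because $v$ has compact support. Thus the energy of $u$ is \eqref{eqn:form}, and the lemma follows by taking closures.
\end{proof}

\begin{rem}
With a single radial variable, the same computation together with Lemma \ref{lem:relation} and Example \ref{exa:ball} gives
\[
\ZD_{B^4}(\theta,t)=\ZD_{B^2_1}(t)-\ZD_{B^2_2}(t)\qquad\text{for all }t>0 .
\]
For the Neumann problem the last term of \eqref{eqn:parts} survives as a boundary term, and its coefficient $\delta_j$ remembers the dimension. This is what will separate the two spectra in \S\ref{sec:neumann}.
\end{rem}

\begin{proof}[Proof of Theorem \ref{thm:alternating}]
The form \eqref{eqn:form} treats the five variables alike, so $A(\sigma Q,\sigma\nu)$ is unitarily equivalent to $A(Q,\nu)$. By Lemma \ref{lem:separation},
\[
\ZD_{\Omega(\sigma Q)}(t)=\sum_\nu\ \prod_{i=1}^5m_i\big((\sigma\nu)_i\big)\,\Tr e^{-tA(Q,\nu)}.
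\]
Each of these series converges and has nonnegative terms, so we may combine them:
\[
\sum_{\sigma\in S_5}\sgn(\sigma)\ZD_{\Omega(\sigma Q)}(t)=\sum_\nu\det\big(m_i(\nu_j)\big)_{i,j=1}^5\,\Tr e^{-tA(Q,\nu)} .
\]
By Lemma \ref{lem:relation} the rows of every matrix on the right are linearly dependent.
\end{proof}

\section{Two convex polytopes that sound alike}\label{sec:polytopes}

In this section we construct the polytopes of Theorem \ref{thm:polytope}. Identify $\bbR^4$ with $\bbC^2$ through $(z,w)=(x_1+ix_2,x_3+ix_4)$, and let $x\cdot u$ be the real inner product. Put $\zeta=e^{i\pi/4}$ and fix $0<c<1$. Define
\begin{align*}
U&=\{(\zeta^j,c\zeta^k): j+k\text{ even}\}\cup\{(c\zeta^j,\zeta^k): j+k\text{ odd}\},\\
U'&=\{(\zeta^j,c\zeta^k): j+k\text{ odd}\}\cup\{(c\zeta^j,\zeta^k): j+k\text{ even}\}.
\end{align*}
Let $K=\{x: x\cdot u<1\text{ for all }u\in U\}$, and define $K'$ in the same way from $U'$. Each of $U$ and $U'$ spans $\bbR^4$ and is symmetric about the origin, so $K$ and $K'$ are bounded. Our polytopes are
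\[
P=K\cap C,\qquad P'=K'\cap C,\qquad\text{where } C=\{x:\ x_2,x_3,x_4>0\}.
\]

\begin{prop}\label{prop:iso}
The polytopes $P$ and $P'$ have the same Dirichlet spectrum and the same Neumann spectrum.
\end{prop}

\begin{proof}
Let $G$ be the group of orthogonal maps that preserve $U$. It preserves $K$, and it contains
\begin{gather*}
s_1(z,w)=(\bar z,w),\qquad s_2(z,w)=(z,\bar w),\qquad s_3(z,w)=(i\bar z,w),\\
\kappa(z,w)=(z,iw),\qquad \gamma(z,w)=(\zeta w,z).
\end{gather*}
Indeed, the first four maps preserve the moduli of $z$ and $w$ and the parity of $j+k$, while $\gamma$ exchanges the moduli and changes the parity. Put $s_2'=\kappa s_2\kappa^{-1}$, which is the reflection $(z,w)\mapsto(z,-\bar w)$, and let $H_0=\{1,s_2,s_2',\kappa^2\}$.

The cone $C$ is a chamber of $H=H_0\cup s_1H_0$. The rotation $(z,w)\mapsto(\zeta z,w)$ takes $K'$ to $K$, and it takes $C$ to a chamber $C'$ of $H'=H_0\cup s_3H_0$. Hence $P'$ is congruent to $K\cap C'$. By Lemma \ref{lem:reflection} it is enough to show that $s_1h$ is conjugate to $s_3h$ in $G$ for each $h\in H_0$.

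Since $\gamma^{-1}(z,w)=(w,\zeta^{-1}z)$, we have
\[
\gamma s_1\gamma^{-1}=s_2,\qquad \gamma s_2\gamma^{-1}=s_3,\qquad \gamma^2(z,w)=(\zeta z,\zeta w).
\]
So $\gamma^2$ conjugates $s_1$ to $s_3$ and commutes with $\kappa^2$. This settles $h=1$ and $h=\kappa^2$. Next, $\gamma$ conjugates $s_1s_2$ to $s_2s_3=s_3s_2$, which settles $h=s_2$. Finally, $\kappa$ commutes with $s_1$ and $s_3$, so conjugation by $\kappa$ reduces the case $h=s_2'$ to the case $h=s_2$.
\end{proof}

To see that the polytopes are different, we first list their facets.

\begin{lemma}\label{lem:facets}
The polytope $P$ has $18$ facets. Three lie in the walls of $C$, and the others lie in the hyperplanes $x\cdot u=1$ with $u\in U\cap\overline C$. A facet lies in a wall if and only if its outward normal has nonpositive inner product with the outward normal of every other facet. The same holds for $P'$ and $U'$.
\end{lemma}

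\begin{proof}
The set $U$ is invariant under sign changes of the coordinates. If $u\in U$ is not in $\overline C$, replacing its last three coordinates by their absolute values increases $x\cdot u$ for all $x\in C$. So the inequality given by $u$ is redundant on $C$.

Now let $u\in U\cap\overline C$. All vectors of $U$ have the same length, so every $x\in C$ close to $u$ satisfies $x\cdot u>x\cdot\tilde u$ for all other $\tilde u\in U$. The points $x/(x\cdot u)$ then fill a relatively open subset of the hyperplane $x\cdot u=1$ contained in $\partial P$, so $u$ gives a facet. Each wall gives a facet because $0\in K$.

The set $U\cap\overline C$ contains exactly one vector for each pair $(j,k)$ with $0\le j\le4$ and $0\le k\le2$, so there are $15+3$ facets. The outward normal of a wall has nonpositive inner product with every vector of $\overline C$ and with the other wall normals. On the other hand, two vectors of $U\cap\overline C$ with the same $j$ and different $k$ have positive inner product. The argument for $P'$ is identical.
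\end{proof}

\begin{prop}\label{prop:noncong}
The polytopes $P$ and $P'$ are not congruent.
\end{prop}

\begin{proof}
Suppose that an isometry $\Phi$ of $\bbR^4$ takes $P$ to $P'$. By Lemma \ref{lem:facets} it permutes the walls, so it preserves $C$ and the $x_1$-axis. This axis meets each of $\overline P$ and $\overline{P'}$ in a segment centered at the origin. Hence $\Phi$ is linear, sends $x_1$ to $\pm x_1$, and permutes $x_2,x_3,x_4$. By Lemma \ref{lem:facets} again, it maps $U\cap\overline C$ onto $U'\cap\overline C$.

The vector $(1,0,c,0)$ lies in $U\cap\overline C$. Its image has first coordinate $\pm1$ and exactly one other nonzero coordinate. Since $c<1$, the vectors of $U'$ with first coordinate $\pm1$ are $(\pm1,c\zeta^k)$ with $k$ odd, and these have two other nonzero coordinates. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:polytope}]
For $n=4$ the theorem follows from Propositions \ref{prop:iso} and \ref{prop:noncong} and Lemma \ref{lem:facets}. For $n>4$, the products of $P$ and $P'$ with $(0,1)^{n-4}$ are isospectral for both boundary conditions. In each product, the facet normals coming from the cube are exactly those that are parallel or orthogonal to every other facet normal. A congruence between the products would therefore respect the splitting $\bbR^4\times\bbR^{n-4}$ and induce a congruence between $P$ and $P'$.
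\end{proof}

\section{The Neumann spectrum is inaudible}\label{sec:neumann}

We now turn to Theorem \ref{thm:DN}. From here on $C=C_1\times\dots\times C_5\subset\bbR^{16}$. This is a chamber of the group $H$ of sign changes of six of the coordinates. Write $u_j=|y_j|^2$ and
\[
V=\prod_{i<j}(u_j-u_i)=\det\big(u_j^{\,i}\big)_{0\le i\le4,\ 1\le j\le5}.
\]
As a function of $y$, this is an $H$-invariant homogeneous polynomial of degree $20$.

For small $|\epsilon|$ the function $|y|^{20}+\epsilon V$ is positive on the unit sphere $S\subset\bbR^{16}$ and has positive definite Hessian there. By homogeneity it is convex on $\bbR^{16}$. Thus $K_\epsilon=\{|y|^{20}+\epsilon V<1\}$ is an $H$-invariant convex body, and the domain $\Omega_\epsilon=K_\epsilon\cap C$ of \eqref{eqn:Omega} is convex.

\begin{prop}\label{prop:dirichlet}
For small $\epsilon$, the domains $\Omega_\epsilon$ and $\Omega_{-\epsilon}$ have the same Dirichlet spectrum.
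\end{prop}

\begin{proof}
Let $Q_\epsilon=\{r\in\bbR_+^5:|r|^{20}+\epsilon\prod_{i<j}(r_j^2-r_i^2)<1\}$. Then $\Omega(Q_\epsilon)$ is $\Omega_\epsilon$ with the subspace $y_1=0$ removed. This subspace has codimension $4$ and hence zero capacity, so removing it changes neither $H^1_0$ nor the Dirichlet spectrum. Since $\sigma Q_\epsilon=Q_{\sgn(\sigma)\epsilon}$, Theorem \ref{thm:alternating} reads $60\,(\ZD_{\Omega_\epsilon}-\ZD_{\Omega_{-\epsilon}})=0$.
\end{proof}

We will show that the Neumann spectra already differ to first order in $\epsilon$. By Lemma \ref{lem:reflection}, this is a question about $H$-invariant eigenfunctions on the ball $K_0$. Let $E_L$ be the space of real $H$-invariant spherical harmonics of degree $L$ on $S$. Set
\[
\rho_L=\sum_aY_a^2,
\]
where $\{Y_a\}$ is an orthonormal basis of $E_L$. We need two preliminary results on integrals against $\rho_L$. For a homogeneous polynomial $\psi$ on $\bbR^{16}$ and for $p>1$, define
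\[
I_\psi(p)=\sum_{h\in H}\int_{\bbR^{16}}\psi(y)\,e^{-p|y|^2+y\cdot hy}\,dy .
\]

\begin{lemma}\label{lem:gauss}
We have $\int_S\psi\rho_L=0$ for all $L\geq0$ if and only if $I_\psi$ vanishes identically.
\end{lemma}

\begin{proof}
The projection onto spherical harmonics of degree $L$ has kernel $G_L(y\cdot y')$, where $G_L$ is a polynomial of degree exactly $L$ (see \cite[Ch.~IV]{SW}). Hence
\[
\rho_L(y)=\frac1{|H|}\sum_{h\in H}G_L(y\cdot hy).
\]
The $G_L$ form a basis of the polynomials in one variable. So the integrals $\int_S\psi\rho_L$ all vanish if and only if the numbers
\[
b_m=\sum_{h\in H}\int_S\psi(y)\,(y\cdot hy)^m,\qquad m\geq0,
\]
all vanish. Expanding $e^{y\cdot hy}$ and integrating in polar coordinates gives
\[
I_\psi(p)=\sum_{m\geq0}\frac{\Gamma(m+a)}{2\,m!}\,b_m\,p^{-m-a},\qquad a=8+\tfrac12\deg\psi .
\]
The series converges absolutely for $p>1$, and it vanishes identically if and only if every $b_m$ does.
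\end{proof}

\begin{lemma}\label{lem:wronskian}
Let $\Delta$ be the Laplacian of $\bbR^{16}$. Then
\begin{enumerate}
\item $\int_SV\rho_L=0$ for every $L$;
\item $\int_S(\Delta V)\rho_L\neq0$ for some $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\alpha=(p-1)^{-1/2}$ and $\beta=(p+1)^{-1/2}$. In the integral of $e^{-p|y|^2+y\cdot hy}$, a coordinate fixed by $h$ contributes $\sqrt\pi\,\alpha$, and a coordinate reversed by $h$ contributes $\sqrt\pi\,\beta$. After summing over $H$, the variable $y_j$ contributes $\pi^{d_j/2}M_j(p)$, where
\begin{gather*}
M_1=\alpha^4,\qquad M_2=\alpha^3(\alpha+\beta),\qquad M_3=\alpha^2(\alpha+\beta)^2,\\
M_4=\alpha(\alpha+\beta),\qquad M_5=(\alpha+\beta)^2 .
\end{gather*}
Inserting a factor $u_j$ amounts to applying $-d/dp$ to $M_j$. Thus
\begin{equation}\label{eqn:monomial}
I_\psi=\pi^8\prod_{j=1}^5(-1)^{a_j}M_j^{(a_j)}\qquad\text{for }\psi=u_1^{a_1}\cdots u_5^{a_5}.
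\end{equation}
Let $F=\alpha^2\beta^2=(p^2-1)^{-1}$. Then $2F=\alpha^2-\beta^2$ and $2pF=\alpha^2+\beta^2$, and we have
\begin{equation}\label{eqn:Mrelation}
F=M_1-2M_2+M_3,\qquad M_5=2M_4-2F .
\end{equation}
Write $W$ for the Wronskian with respect to $p$. Since $V$ has degree $10$ in $u$, formula \eqref{eqn:monomial} gives $I_V=\pi^8W(M_1,\dots,M_5)$. This vanishes by \eqref{eqn:Mrelation}, and (1) follows from Lemma \ref{lem:gauss}.

For (2), let $\partial_j=\partial/\partial u_j$. Then
\[
\Delta V=-\sum_{j=1}^5\big(4u_j\partial_j^2V+2d_j\partial_jV\big).
\]
The sums $\sum u_j\partial_j^2V$ and $\sum\partial_jV$ are alternating polynomials in $u$ of degree less than $10$, so they are zero. As $(d_1,\dots,d_5)=(4,4,4,2,2)$, we are left with
\[
\Delta V=4(\partial_4V+\partial_5V).
\]
The polynomial $\partial_jV$ has degree $9$ in $u$, and it is obtained from the determinant $V$ by replacing the $j$th column with $(i\,u_j^{i-1})_i$. Now $iM_j^{(i-1)}=(pM_j)^{(i)}-pM_j^{(i)}$, and $W(M_1,\dots,M_5)=0$. So \eqref{eqn:monomial} gives
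\[
I_{\partial_jV}=-\pi^8\,W(M_1,\dots,pM_j,\dots,M_5).
\]
Substitute $M_5=2M_4-2F$, and recall that $F$ is in the span of $M_1,M_2,M_3$. We obtain
\begin{align*}
I_{\partial_4V}&=-2\pi^8\,W(M_1,M_2,M_3,pM_4,M_4),\\
I_{\partial_5V}&=-2\pi^8\,W(M_1,M_2,M_3,M_4,pM_4)+2\pi^8\,W(M_1,M_2,M_3,M_4,pF),
\end{align*}
and therefore
\[
I_{\Delta V}=8\pi^8\,W(M_1,M_2,M_3,M_4,pF).
\]
The five functions in this Wronskian have the same span as
\[
\alpha^4,\quad\alpha^3\beta,\quad\alpha^2,\quad\alpha\beta,\quad\beta^2 .
\]
These have distinct orders of growth as $p\to1^+$, so they are linearly independent. They are also real analytic on $(1,\infty)$, so their Wronskian is not identically zero. Lemma \ref{lem:gauss} now gives (2).
\end{proof}

\begin{prop}\label{prop:neumann}
For all sufficiently small $\epsilon\neq0$, the domains $\Omega_\epsilon$ and $\Omega_{-\epsilon}$ have different Neumann spectra.
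\end{prop}

\begin{proof}
List the Neumann eigenvalues of $\Omega_\epsilon$ as $\mu_1(\epsilon)\le\mu_2(\epsilon)\le\cdots$. Given a Neumann eigenvalue $\mu$ of $\Omega_0$, let $\Lambda_\mu(\epsilon)$ be the sum of the $\mu_i(\epsilon)$ over those $i$ with $\mu_i(0)=\mu$. It is enough to find $\mu$ with $\Lambda_\mu'(0)\neq0$, for then $\Lambda_\mu(\epsilon)\neq\Lambda_\mu(-\epsilon)$ when $\epsilon\neq0$ is small.

We begin by recalling Hadamard's formula in the form we need. Let $\chi$ be a smooth function that equals $0$ near $0$ and $1$ near $1$. The map
\[
y\longmapsto\big(1+\epsilon\chi(|y|)V(y/|y|)\big)^{-1/20}\,y
\]
is an $H$-equivariant diffeomorphism from the ball $K_0$ to $K_\epsilon$. Its derivative $X$ at $\epsilon=0$ has normal component $-V/20$ on $S$. Pulling back the energy and the $L^2$ inner product gives forms on the fixed space $H^1(K_0)^H$ that depend analytically on $\epsilon$. By Lemma \ref{lem:reflection} and analytic perturbation theory \cite[Ch.~VII]{Kato}, the function $\Lambda_\mu$ is differentiable at $0$, and
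\[
\Lambda_\mu'(0)=\sum_\phi\int_{K_0}\Big[(|\nabla\phi|^2-\mu\phi^2)\dv X-2\nabla\phi\cdot(DX)\nabla\phi\Big].
\]
Here $\phi$ runs over a real orthonormal basis of the $H$-invariant Neumann eigenfunctions of $K_0$ with eigenvalue $\mu$. The integrand is the divergence of
\[
(|\nabla\phi|^2-\mu\phi^2)X-2(X\cdot\nabla\phi)\nabla\phi ,
\]
and the normal derivative of $\phi$ vanishes on $S$. Hence
\begin{equation}\label{eqn:hadamard}
\Lambda_\mu'(0)=-\frac1{20}\sum_\phi\int_S\big(|\nabla\phi|^2-\mu\phi^2\big)V .
\end{equation}

We may take a basis consisting of functions $R(|y|)Y_a(y/|y|)$, where $Y_a$ runs over an orthonormal basis of some $E_L$. The factor $R$ is a normalized eigenfunction, in $L^2((0,1),r^{15}dr)$, of the form
\begin{equation}\label{eqn:radial}
\int_0^1\Big(R'(r)^2+\frac{L(L+14)}{r^2}R(r)^2\Big)r^{15}\,dr .
\end{equation}
It solves a second order differential equation with $R'(1)=0$. So $R(1)\neq0$, and for each $L$ the eigenvalues of \eqref{eqn:radial} are simple.

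Next we compute the contribution of one pair $(L,R)$ to \eqref{eqn:hadamard}. Let $\Delta_S$ and $\nabla_S$ be the Laplacian and gradient of $S$. On $S$ we have
\[
\sum_a|\nabla_SY_a|^2=L(L+14)\rho_L-\tfrac12\Delta_S\rho_L,\qquad \Delta_SV=\Delta V+680\,V .
\]
Integrating by parts on $S$ and using Lemma \ref{lem:wronskian}(1), we find that the contribution is
\[
\frac{R(1)^2}{40}\,T_L,\qquad\text{where } T_L=\int_S(\Delta V)\rho_L .
\]

By Lemma \ref{lem:wronskian}(2) there is a smallest $L_0$ with $T_{L_0}\neq0$; in particular $E_{L_0}\neq0$. Let $\mu$ be the lowest eigenvalue of \eqref{eqn:radial} for $L=L_0$, and let $R_0$ be the corresponding eigenfunction. The lowest eigenvalue of \eqref{eqn:radial} is strictly increasing in $L$, so no degree $L>L_0$ occurs in the $\mu$-eigenspace. Any degree $L<L_0$ that occurs has $T_L=0$. Therefore
\[
\Lambda_\mu'(0)=\frac{R_0(1)^2}{40}\,T_{L_0}\neq0 . \qedhere
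\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:DN}]
For $n=16$, combine Propositions \ref{prop:dirichlet} and \ref{prop:neumann}. For $n>16$, take the products of $\Omega_\epsilon$ and $\Omega_{-\epsilon}$ with $(0,1)^{n-16}$. For each boundary condition this multiplies both heat traces by the same positive function. So the Dirichlet traces remain equal and the Neumann traces remain different.
\end{proof}

\begin{rem}
The number $16$ is the sum of the dimensions of the cones in Lemma \ref{lem:relation}, and we have no reason to think that it is optimal. Our method also does not decide whether two convex domains can have the same Neumann spectrum and different Dirichlet spectra.
\end{rem}

\begin{thebibliography}{99}

\bibitem{Ber} P. B\'erard, \emph{Transplantation et isospectralit\'e. I}, Math. Ann. \textbf{292} (1992), 547--559.

\bibitem{BB} P. B\'erard and G. Besson, \emph{Spectres et groupes cristallographiques. II. Domaines sph\'eriques}, Ann. Inst. Fourier (Grenoble) \textbf{30} (1980), 237--248.

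\bibitem{BW} P. B\'erard and D. Webb, \emph{On ne peut pas entendre l'orientabilit\'e d'une surface}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{320} (1995), 533--536.

\bibitem{BCDS} P. Buser, J. Conway, P. Doyle and K.-D. Semmler, \emph{Some planar isospectral domains}, Internat. Math. Res. Notices (1994), 391--400.

\bibitem{Don} H. Donnelly, \emph{Spectrum and the fixed point sets of isometries. I}, Math. Ann. \textbf{224} (1976), 161--170.

\bibitem{DGS} E. B. Dryden, V. Guillemin and R. Sena-Dias, \emph{Equivariant inverse spectral theory and toric orbifolds}, Adv. Math. \textbf{231} (2012), 1271--1290.

\bibitem{Durso} C. Durso, \emph{On the inverse spectral problem for polygonal domains}, Ph.D. thesis, Massachusetts Institute of Technology, 1988.

\bibitem{GW} C. Gordon and D. Webb, \emph{Isospectral convex domains in Euclidean space}, Math. Res. Lett. \textbf{1} (1994), 539--545.

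\bibitem{GWhyp} C. Gordon and D. Webb, \emph{Isospectral convex domains in the hyperbolic plane}, Proc. Amer. Math. Soc. \textbf{120} (1994), 981--983.

\bibitem{GWW} C. Gordon, D. Webb and S. Wolpert, \emph{Isospectral plane domains and surfaces via Riemannian orbifolds}, Invent. Math. \textbf{110} (1992), 1--22.

\bibitem{GM} D. Grieser and S. Maronna, \emph{Hearing the shape of a triangle}, Notices Amer. Math. Soc. \textbf{60} (2013), 1440--1447.

\bibitem{ellipse} \emph{Hearing the shape of an ellipse from the first two eigenvalues}, preprint, 2026, arXiv:2612.16998.

\bibitem{Her} P. Herbrich, \emph{On inaudible properties of broken drums: isospectrality with mixed Dirichlet--Neumann boundary conditions}, preprint, arXiv:1111.6789.

\bibitem{Kac} M. Kac, \emph{Can one hear the shape of a drum?}, Amer. Math. Monthly \textbf{73} (1966), no.~4, part II, 1--23.

\bibitem{Kato} T. Kato, \emph{Perturbation theory for linear operators}, second edition, Springer, Berlin, 1976.

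\bibitem{LP} M. Larsen and R. Pink, \emph{Determining representations from invariant dimensions}, Invent. Math. \textbf{102} (1990), 377--398.

\bibitem{SW} E. M. Stein and G. Weiss, \emph{Introduction to Fourier analysis on Euclidean spaces}, Princeton University Press, Princeton, 1971.

\bibitem{Sun} T. Sunada, \emph{Riemannian coverings and isospectral manifolds}, Ann. of Math. (2) \textbf{121} (1985), 169--186.

\bibitem{Ura} H. Urakawa, \emph{Bounded domains which are isospectral but not congruent}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{15} (1982), 441--456.

\end{thebibliography}

\end{document}
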